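# The Lusternik–Schnirelmann category of Sp(4) is 6, and that of Sp(n) is subquadratic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We normalize category so that a point has category 0. The previously known values for the symplectic groups are cat Sp(1) = 1, cat Sp(2) = 3 (Schweitzer [Sch]), and cat Sp(3) = 5 (Fernández-Suárez, Gómez-Tato, Strom and Tanré [FGST]; also Iwase and Mimura [IM]). For $n\ge4$, the best general bounds I know of are
$$n+2\le \operatorname{cat}Sp(n)\le n(n+1)/2 .$$
The lower bound is due to Iwase and Mimura [IM], and the upper bound to Macías-Virgós and Pereira-Sáez [MP]. Hunziker and Sepanski [HS] conjectured that
$$\operatorname{cat}Sp(n)=\operatorname{cat}Spin(2n+1)=\lfloor (n+2)^2/4\rfloor-1 .$$

We determine the first open value and improve both general bounds.

**Theorem A.** $\operatorname{cat}Sp(4)=6$.

**Theorem B.** $\operatorname{cat}Sp(n)=o(n^2)$ as $n\to\infty$. Moreover, for every $n$,
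$$\operatorname{cat}Sp(n)\le\max\left\{\left\lfloor\frac{n^2+3n}{4}\right\rfloor+2,\ \left\lceil\frac{2n^2+n-3}{6}\right\rceil\right\}.$$

**Theorem C.** $\operatorname{cat}Sp(n)\ge n+3$ for all sufficiently large $n$.

So the pattern $2n-1$ suggested by the first three values fails at $n=4$. Both conjectured descriptions of cat Sp(n) also fail there, since cat Spin(9) = 8 [IK]. By Theorem B, the conjectured formula is strictly too large for all large $n$. The explicit bound is smaller than $n(n+1)/2$ for every $n\ge4$. The $o(n^2)$ bound uses the nilpotence theorem and comes with no explicit rate. The exact values for $n\ge5$ remain open.

The main idea is that the stable obstruction to $\operatorname{cat}Sp(n)<N$ lies in the homotopy of a spectrum with only even cells, where it has Adams–Novikov filtration at least $N-n$. Theorem B then follows from vanishing lines. For Theorem A we kill the obstruction by an explicit Adams–Novikov differential. The use of stable fundamental classes to study category goes back to Rudyak [Ru].

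Throughout, $G=Sp(n)$, $d=\dim G=2n^2+n$, and $\Omega=\Omega G$. Recall that $H_*(\Omega;\mathbb Z)$ is polynomial on generators of degrees $2,6,\dots,4n-2$.

## 2. Euler classes

Let $E\to B$ be a fibration over a finite complex. Let $Y_E$ be the parametrized spectrum whose fibre at $b$ is the cofibre of $\Sigma^\infty_+E_b\to S$. The fibrewise map $e(E):S\to Y_E$ is the stable cohomotopy Euler class. It is multiplicative under fibrewise join. If the fibres are $q$-connected and $e(E)=0$, then $E$ has a section over the $(2q+1)$-skeleton [KW, §3].

Let $J_N\to G$ be the $N$-fold fibrewise join of the path fibration. We use the following standard facts; see [CLOT].

- $\operatorname{cat}G<N$ if and only if $J_N$ has a section.
- The fibre of $J_N$ is $\Sigma^{N-1}\Omega^{\wedge N}$, which is $(3N-2)$-connected.
- $J_N\to G$ is equivalent to the inclusion of the stage $B_{N-1}$ of the bar construction $B\Omega\simeq G$.

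The Euler class of $J_N$ is $e^N$, where $e$ is the Euler class of the path fibration.

**Lemma 1.** Suppose $e^N=0$.

(a) If $d\le 6N-3$, then $\operatorname{cat}G<N$.

(b) If $N<d$, then $\operatorname{cat}G<N\lceil\log_2(d/N)\rceil$.

*Proof.* The fibration $J_N$ has a section over the $(6N-3)$-skeleton, which proves (a).

Suppose $J_{kN}$ has a section over the $m$-skeleton. Convert the inclusion of that skeleton into a fibration $E\to G$. Its fibres are $(m-1)$-connected, and it maps to $J_{kN}$ over $G$. The join $E*J_N$ has $(m+3N-1)$-connected fibres and Euler class $e(E)e^N=0$. It therefore has a section over the $2m$-skeleton, and so does $J_{(k+1)N}$. By induction, $J_{kN}$ has a section over the $2^kN$-skeleton. ∎

**Lemma 2.** The class $e^{n+1}$ vanishes after inverting 2.

*Proof.* We use the cover of [HS]. Let $\theta_1\le\dots\le\theta_n$ in $[0,\pi]$ be the eigenangles of $A\in G$, and put $\theta_0=0$ and $\theta_{n+1}=\pi$. The open sets $U_k=\{\theta_{n-k}<\theta_{n-k+1}\}$, for $0\le k\le n$, cover $G$.

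On $U_k$ there is a continuous invariant splitting $\mathbb H^n=W^\perp\oplus W$ with $\dim W=k$, such that $A$ has no eigenvalue $-1$ on $W^\perp$ and no eigenvalue $1$ on $W$. The logarithms of $A|_{W^\perp}$ and $-A|_W$ deform $U_k$ into the Grassmannian $Gr_k\subset G$ of involutions with $k$-dimensional $(-1)$-eigenspace.

Let $Z\to Gr_k$ be the bundle of elements $J\in Sp(W)$ with $J^2=-1$. The paths $\exp(tJ)$, $0\le t\le\pi$, show that $Z\to G$ is null, so $e$ pulls back to zero on $Z$. The fibre $Sp(k)/U(k)$ has Euler characteristic $2^k$. The fibrewise Becker–Gottlieb transfer thus shows that $e|_{Gr_k}$ vanishes after inverting 2. The same then holds for $e|_{U_k}$. A product of classes vanishing on the members of an open cover is zero. ∎

For $N>n$ it therefore suffices to prove $e^N=0$ at the prime 2. **In §§3–5, all spectra and homology groups are localized at 2.**

## 3. The filtration of the obstruction

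Call a spectrum *even* if it is bounded below, of finite type, and has only even cells. We work in Pstrągowski's category of even $MU$-synthetic spectra [Ps], with the motivic grading used in [GIKR]. We write $\mathbb 1$ for its unit and $\Gamma X$ for the synthetic analogue of $X$. We need these facts from those papers.

**(S1)** The category is stable and symmetric monoidal. It is generated by compact invertible spheres $S^{s,w}$, with $\Sigma=\Sigma^{1,0}$. Inverting $\tau\in\pi_{0,-1}\mathbb 1$ gives a colimit-preserving symmetric monoidal functor Re to spectra.

**(S2)** On even spectra, $\Gamma$ is fully faithful and symmetric monoidal, and $\mathrm{Re}\,\Gamma=\mathrm{id}$. It carries even cell structures to cell structures with cells $S^{2w,w}$.

**(S3)** For even $X$ and $f=2w-s$,
$$\pi_{s,w}(\Gamma X/\tau)=\operatorname{Ext}^{f,2w}_{MU_*MU}(MU_*,MU_*X).$$
The map $\mathrm{Re}:\pi_{s,w}\Gamma X\to\pi_sX$ lands in Adams–Novikov filtration at least $f$. It is injective if $f\le2$.

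**(S4)** $\pi_{s,w}\mathbb 1=0$ if $s<0$ or $w>s$, and $\pi_{0,*}\mathbb 1=\mathbb Z_{(2)}[\tau]$.

Let $H$ be the zeroth Postnikov truncation of $\mathbb 1$ with respect to the degree $s$, so $\pi_{**}H=\mathbb Z_{(2)}[\tau]$. Let $\mathcal A$ be an algebra that is connective in this sense, with $\pi_{0,*}\mathcal A=\mathbb Z_{(2)}[\tau]$. The usual Hurewicz induction gives:

$(*)$ If $L$ is a bounded below $\mathcal A$-module and $\pi_{**}(H\otimes_{\mathcal A}L)$ is free over $\mathbb Z_{(2)}[\tau]$, then $L$ has an $\mathcal A$-cell structure with one cell per basis element, attached in order of dimension.

Put $\mathcal R=\Gamma\Sigma^\infty_+\Omega$ and $\mathcal B=\mathbb 1\otimes_{\mathcal R}\mathbb 1$, with bar filtration $\mathcal B_k$. Then $\mathrm{Re}\,\mathcal B_k=\Sigma^\infty_+B_k$. We write $d_B$ for the algebraic bar differential.

**Proposition 3.** For $N>n$ there is an even spectrum $M_N$ with $\mathcal B/\mathcal B_{N-1}\simeq\Sigma^N\Gamma M_N$ and
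$$H_*M_N=\operatorname{coker}\big(d_B:(\widetilde H_*\Omega)^{\otimes(N+1)}\to(\widetilde H_*\Omega)^{\otimes N}\big).\tag{1}$$
There is a class $[G]\in\pi_{d,n^2}\mathcal B$ whose image $e_N\in\pi_{d-N,n^2}\Gamma M_N$ satisfies $\mathrm{Re}(e_N)=0$ if and only if $e^N=0$.

*Proof.* The ring $\pi_{**}(H\otimes\mathcal R)=(H_*\Omega)[\tau]$ is polynomial over $\mathbb Z_{(2)}[\tau]$, on generators of bidegrees $(4i-2,2i-1)$ for $1\le i\le n$. Its bar complex is exact in lengths greater than $n$.

Hence the $H$-homology of $\Sigma^{-N}\mathcal B/\mathcal B_{N-1}$ is the cokernel (1) with $\tau$ adjoined. This cokernel embeds in $(\widetilde H_*\Omega)^{\otimes(N-1)}$, so it is free. By $(*)$, the object has only cells $S^{2w,w}$. Inductively, its attaching maps lie in groups with $f=1$, so by (S3) they are determined by their realizations. The object is therefore $\Gamma$ of its realization $M_N$.

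We construct $[G]$ by Gorenstein duality, in the spirit of [DGI]. The Künneth spectral sequence for $H\otimes_{\mathcal R}\mathbb 1$ starts with an exterior algebra over $\mathbb Z_{(2)}[\tau]$ on $n$ generators. It collapses, because this algebra is free and after inverting $\tau$ the abutment $H_*G$ has the same rank $2^n$. So $\mathbb 1$ is a finite cell $\mathcal R$-module by $(*)$.

The right module $\mathcal D=\operatorname{Hom}_{\mathcal R}(\mathbb 1,\mathcal R)$ is therefore bounded below, and
$$H\otimes\mathcal D=\operatorname{Hom}_{H\otimes\mathcal R}(H,H\otimes\mathcal R).$$
By the Koszul resolution, the homotopy of this object is free of rank one, on a class of bidegree $(-d,-n^2)$. By $(*)$ again, $\mathcal D\simeq S^{-d,-n^2}$.

An $\mathcal R$-action on a sphere is an algebra map $\mathcal R\to\mathbb 1$. By (S2), such a map is determined by its realization. The realization of $\mathcal D$ is the dualizing spectrum of $\Omega$, which is the fibre of the Spivak fibration of $G$ with its holonomy action [Kl]. This action is trivial because $G$ is parallelizable. So $\mathcal R$ acts on $\mathcal D$ through the augmentation, and
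$$\operatorname{Hom}_{\mathcal R}(\mathbb 1,L)\simeq\Sigma^{-d,-n^2}\,\mathbb 1\otimes_{\mathcal R}L$$
naturally in $L$. Let $[G]$ correspond to the identity of $\mathbb 1$.

Now realize this equivalence, and regard parametrized spectra over $G$ as $\Sigma^\infty_+\Omega$-modules. By naturality, $e^N:S\to Y_{J_N}$ corresponds to the image of $\mathrm{Re}[G]$ in $\pi_d^s(G/B_{N-1})$. That image is $\mathrm{Re}(e_N)$. ∎

The bottom cell of $M_N$ has dimension $2N$. After shifting it to dimension zero, $e_N$ has stem and filtration
$$s=d-3N,\qquad f=N-n.\tag{2}$$

## 4. Proof of Theorem B

**Lemma 4.** Let $X$ be an even spectrum with cells in nonnegative dimensions. Let $z\in\pi_{s,w}\Gamma X$ and $f=2w-s$.

(a) If $s<5f-16$, then $\mathrm{Re}(z)=0$.

(b) For every $\lambda>0$ there is a constant $C$, independent of $X$, such that $\mathrm{Re}(z)=0$ whenever $f>\lambda s+C$.

*Proof.* (a) We use the slope $1/5$ line for $C\eta$; compare [AM]. Adams's vanishing theorem [Ad] implies that, over the Steenrod algebra, $\operatorname{Ext}^{k,t}(H^*(S/2),\mathbb F_2)=0$ for $t<3k-2$. Filter by the cells of $X$ and use the algebraic Novikov filtration. The Adams–Novikov $E_2$-term of $X\wedge C\eta$ is then built from nonnegative shifts of these groups, with internal degrees doubled. So in filtration $k$ it vanishes in stems below $5k-4$.

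By (S3), if $s<5f-4$, every element of $\pi_{s,w}\Gamma(X\wedge C\eta)$ is divisible by all powers of $\tau$. It is then zero by (S4). Since $\Gamma(X\wedge C\eta)=\Gamma X/\eta$ with $\eta\in\pi_{1,1}\mathbb 1$, the class $z$ is divisible by $\eta$ in this range.

Division by $\eta$ lowers both $s$ and $f$ by one. If $s<5f-16$, we can divide four times, and $\mathrm{Re}(\eta^4)=0$.

(b) This is a uniform version of the Hopkins–Smith vanishing curve, and we follow the method of [HPS]. By a theorem of J. Smith (see [DHS, §4]), there is a finite spectrum $F$ with nonzero torsion-free homology whose Adams–Novikov $E_2$-term vanishes above a line of slope $\lambda$.

Let $j:J\to S$ be the fibre of the unit $S\to F\wedge DF$. Then $MU\wedge j$ is null. By the smash nilpotence theorem [DHS, Theorem 1], $j^{\wedge k}$ is null for some $k$. So $X$ is a retract of $\operatorname{cofib}(j^{\wedge k})\wedge X$. This spectrum has a finite filtration with quotients
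$$Z_i=F\wedge(DF\wedge J^{\wedge i}\wedge X),\qquad 0\le i<k.$$
The factors in parentheses have free homology and are bounded below independently of $X$. Filtering them by cells shows that the $E_2$-terms of the $Z_i$ vanish in filtrations $f'>\lambda s+C'$, with $C'$ independent of $X$.

Let $T_{f'}$ be the $f'$-th smash power of the fibre of $S\to MU$. In the range just given, the map $\pi_s(T_{f'+1}\wedge Z_i)\to\pi_s(T_{f'}\wedge Z_i)$ is zero. Indeed, by $E_2$-vanishing its image lifts arbitrarily far up the Adams tower, whose connectivity tends to infinity. A diagram chase through the $k$ quotients shows that $\pi_s(T_{f'+k}\wedge X)\to\pi_s(T_{f'}\wedge X)$ is zero. Now apply (S3). ∎

*Proof of Theorem B.* By (2), the inequality in Lemma 4(a) is $N>(n^2+3n)/4+2$. For such $N$, Lemma 2 and Proposition 3 give $e^N=0$. If also $N\ge(d+3)/6$, then $\operatorname{cat}G\le N-1$ by Lemma 1(a). This is the explicit bound.

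Let $N(n)$ be the least $N$ with $e^N=0$. Lemma 4(b) gives $N(n)\le n+\lambda d+O_\lambda(1)$ for every $\lambda>0$. So $r=N(n)/d$ tends to zero. By Lemma 1(b),
$$\operatorname{cat}G/d<r\lceil\log_2(1/r)\rceil\longrightarrow0.\qquad∎$$

## 5. Proof of Theorem A

Let $n=4$, so $d=36$. We have $\operatorname{cat}G\ge6$ by [IM]. Since $36\le6\cdot7-3$, Lemmas 1(a) and 2 and Proposition 3 reduce the theorem to showing that
$$e_7\in\Pi:=\pi_{29,16}\Gamma M_7$$
has zero realization.

We define a homomorphism $\Theta$ on $\Pi$ and prove three things:

1. $\Theta(e_7)$ is zero or a specific element $\vartheta$.
2. $\vartheta$ is the value of $\Theta$ on a $\tau$-torsion class.
3. Re vanishes on $\ker\Theta$.

### 5.1. The K-homology of $\Omega$

For even $X$, we regard $K_0X$ as a lattice in $H_*(X;\mathbb Q)$ by the Chern character. We need explicit coordinates on $R=K_0\Omega$; compare [Cl].

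The ring $K_0\Omega SU(8)$ is polynomial on classes $\beta_1,\dots,\beta_7$ coming from $\mathbb CP^7$. In the series
$$g(x)=1+\sum_i\beta_i(e^x-1)^i \pmod{x^8},$$
the coefficient of $x^k$ is homogeneous of degree $2k$. The coefficients of $\log g$ span the rational primitives of the Hopf algebra $H_*\Omega SU(8)$.

Put $p=e^x+e^{-x}-2$. There is a unique factorization
$$g=\alpha(p)\big(1+t(p)(e^x-1)\big),\qquad t=t_0+t_1p+t_2p^2+t_3p^3,$$
where $\alpha$ is a polynomial modulo $p^4$ with constant term 1. Here $t_i$ is $\beta_{2i+1}$ plus an integral polynomial in earlier $\beta$'s. Define $u_i$, homogeneous of degree $4i+2$, by
$$\sum_{i=0}^3 u_ix^{2i+1}=\frac{g(x)-g(-x)}{g(x)+g(-x)}=\frac{t\,\sinh x}{1+tp/2}.\tag{3}$$

The map $H^*SU(8)\to H^*Sp(4)$ is onto, so $\Omega\to\Omega SU(8)$ takes polynomial generators in homology to polynomial generators. Hence $R$ is a saturated subring of $K_0\Omega SU(8)$. Rationally it is generated by the odd coefficients of $\log g$. The series (3) is the hyperbolic tangent of the odd part of $\log g$, so $R\otimes\mathbb Q=\mathbb Q[u_i]=\mathbb Q[t_i]$. The subring generated by the $t_i$ is also saturated. Therefore
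$$R=\mathbb Z_{(2)}[t_0,t_1,t_2,t_3].$$

Put $a=t_0$, and write $t/(1+tp/2)=\sum s_ip^i$. Expanding (3) gives $u_0=s_0=a$ and
$$\begin{aligned}
s_1&=t_1-\tfrac12a^2, & u_1&=s_1+\tfrac16a,\\
s_2&=t_2-at_1+\tfrac14a^3, & u_2&=s_2+\tfrac14s_1+\tfrac1{120}a,\\
s_3&=t_3-at_2-\tfrac12t_1^2+\tfrac34a^2t_1-\tfrac18a^4,\quad & u_3&=s_3+\tfrac13s_2+\tfrac1{40}s_1+\tfrac1{5040}a.
\end{aligned}\tag{4}$$
The Adams operation $\psi=\psi^{-1}$ negates each $u_i$, so
$$\psi(t)=-t/(1+tp).\tag{5}$$

The top homogeneous term of $t_i$ is $u_i$. Thus $H_*\Omega=\mathbb Z_{(2)}[u_0,\dots,u_3]$.

Write $\partial$ for the dual of $Sq^2$. If a K-homology class of an even spectrum has the form $m+\frac12m'+(\text{lower terms})$ with $|m'|=|m|-2$, then $\partial m=m'$ modulo 2. So (4) gives
$$\partial u_1=u_0^2,\qquad\partial u_2=0,\qquad\partial u_3=u_1^2.\tag{6}$$
Also $Sq^4_*u_2\equiv u_1$ modulo $u_0^3$, because $Sq^4:H^7(G;\mathbb F_2)\to H^{11}(G;\mathbb F_2)$ is nonzero.

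### 5.2. The homomorphism $\Theta$

Let $I\subset R$ be the augmentation ideal and $V=I/I^2$. As in (1),
$$K_0M_7=I^{\otimes7}/d_BI^{\otimes8}.$$

The quasi-projective space $Q=S^3\cup e^7\cup e^{11}\cup e^{15}$ is a stable retract of $G$ [Ja]. Put $P=\Sigma^{-1}\Sigma^\infty Q$. Its second cell is attached by a unit multiple of $2\nu$, the stable class of the Blakers–Massey element. Evaluation followed by retraction gives $r:\Sigma^\infty\Omega\to P$. This map identifies $K_0P$ with $V$, and $H_*P$ with the indecomposables of $H_*\Omega$.

The Alexander–Whitney approximation to the diagonal of the bar construction gives a map $G/B_6\to G^{\wedge7}$. On $B_7/B_6=(\Sigma\Omega)^{\wedge7}$, it is the smash power of evaluation. We obtain
$$\rho:M_7\to P^{\wedge7},$$
which in homology and K-homology projects each tensor factor to the indecomposables.

Modules over $\mathbb 1/\tau$ form the stable category of even $MU_*MU$-comodules [Ps]. Reduce modulo $\tau$, and restrict to the multiplicative formal group over $\mathbb F_2$ with its inversion automorphism. This defines a colimit-preserving symmetric monoidal functor $\Phi$ to the derived category of $\mathbb F_2[C_2]$-modules. For even $X$, it sends $\Gamma X$ to $K_0X/2$ with the action of $\psi$. So it induces maps
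$$\pi_{s,w}\Gamma X\to H^{2w-s}(C_2;K_0X/2).$$
Write $H^*(C_2;\mathbb F_2)=\mathbb F_2[h]$. The classes $\eta\in\pi_{1,1}\mathbb 1$ and $\mu\in\pi_{9,5}\mathbb 1$ both map to $h$, since they are detected in $\pi_1KO$ and $\pi_9KO$.

By (5), $\psi$ acts trivially on $V/2$. Define
$$\Theta:\Pi\to(V/2)^{\otimes7}\qquad\text{by}\qquad\Phi(\rho_*z)=h^3\,\Theta(z).$$
Let $\vartheta$ be the sum of the 42 tensors having one factor $t_2$, one factor $t_1$, and five factors $t_0$.

**Lemma 5.** $\Theta(e_7)\in\{0,\vartheta\}$.

*Proof.* The object $\Phi\mathcal B$ is the bar complex of $R/2$. Let $C^\bullet$ be the dual cobar algebra, and let $E=H^*(C_2;C^\bullet)$, an $\mathbb F_2[h]$-algebra. The class $\Phi[G]$ is a map $\mathbb F_2[4]\to\Phi\mathcal B$. Evaluation on it is an $\mathbb F_2[h]$-linear map
$$\textstyle\int:E^k\to H^{k-4}(C_2;\mathbb F_2).$$
Let $x_i\in C^1$ be the invariant cocycle that extracts the coefficient of $t_i$. The coefficient of $t_{i_1}\otimes\dots\otimes t_{i_7}$ in $h^3\Theta(e_7)$ is $\int x_{i_1}\cdots x_{i_7}$.

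Modulo 2 and $I^3$, formula (5) fixes $t_0$ and $t_2$, and sends $t_1\mapsto t_1+t_0^2$ and $t_3\mapsto t_3+t_1^2$. Apply the total differential $d_B^*+h(1+\psi)$ to the cochains extracting the coefficients of the quadratic monomials. This gives the following relations in $E$:
$$x_ix_j=x_jx_i,\qquad x_0^2=hx_1,\qquad x_1^2=hx_3,\qquad x_2^2=x_3^2=0.$$
Every monomial therefore reduces to zero or to a power of $h$ times a squarefree monomial. For degree reasons, $\int$ kills squarefree monomials of length less than four.

A monomial $\prod x_i^{k_i}$ of length seven reduces to $h^3x_0x_1x_2x_3$ exactly when $k_2=1$ and $k_0+2k_1+4k_3=7$. This forces $(k_0,k_1,k_2,k_3)=(5,1,1,0)$. All 42 orderings of this monomial have the same integral. ∎

### 5.3. An explicit differential

**Lemma 6.** There is $z_0\in\Pi$ with $\tau z_0=0$ and $\Theta(z_0)=\vartheta$.

*Proof.* We first construct an element of $K_0M_7$ that is homogeneous of degree 30. Put
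$$b=t_1+a^3,\qquad c=t_2-at_1,\qquad U=u_1+a^3,\qquad v=8u_3+8a^2u_2.$$
Then $b,c\in I$, while $U$ and $v$ are homogeneous of degrees 6 and 14. From (4),
$$U=b-\tfrac12a^2+\tfrac16a,\qquad u_2=c+\tfrac14U-\tfrac1{30}a.$$
Modulo $2I+\mathbb Qa+\mathbb Qa^2$, we have $8u_3\equiv t_1+a^4$ and $8a^2u_2\equiv a^4+a^3$. Hence $v\equiv b$ modulo this subgroup.

Write $y_1\wedge y_2\wedge y_3$ for the alternating sum of the six permuted tensors, and put $\Delta=a\wedge a^2\wedge c$. Modulo $I^{\otimes3}$, the formulas above give
$$a\wedge U\wedge u_2\equiv\tfrac12\Delta,$$
$$a^2\wedge U\wedge u_2\equiv\tfrac12\Delta+\tfrac12\,a\wedge a^2\wedge b,$$
$$\tfrac12\,a\wedge a^2\wedge v\equiv\tfrac12\,a\wedge a^2\wedge b.$$
Define the following homogeneous element of degree 24:
$$Z=(a\wedge U\wedge u_2)\otimes2U+\big(a^2\wedge U\wedge u_2+\tfrac12\,a\wedge a^2\wedge v\big)\otimes a^2.$$
Since $2U\in I$ and $2U+a^2\equiv a$ modulo $2I$, we have $Z\equiv\frac12\Delta\otimes a$ modulo $I^{\otimes4}$.

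Identify the seven tensor positions with the points of the Fano plane. For each of its seven lines $T$, choose a permutation $\sigma_T$ carrying the first three positions to $T$. Set
$$Y=\sum_T\sigma_T(Z\otimes a^{\otimes3}),$$
which is homogeneous of degree 30. Every pair of points lies on exactly one line. Hence $Y\equiv\frac12W$ modulo $I^{\otimes7}$, where $W$ is the sum of all tensors with one factor $c$, one factor $a^2$, and five factors $a$.

Let $W'\in I^{\otimes8}$ be the sum of the eight tensors with one factor $c$ and seven factors $a$. In $d_BW'$, each term of $W$ occurs once and each term containing $ac$ occurs twice. So $W\equiv d_BW'$ modulo 2. The image $y$ of $Y$ in $H_{30}(M_7;\mathbb Q)$ therefore lies in the lattice $K_0M_7$.

By the Hattori–Stong theorem [Ha], a homogeneous rational class of an even spectrum that lies in the K-homology lattice comes from a unique comodule primitive in $MU$-homology. Thus
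$$y\in\operatorname{Ext}^{0,30}(MU_*M_7)=\pi_{30,15}(\Gamma M_7/\tau).$$
Let $z_0=\delta y\in\pi_{29,16}\Gamma M_7$ be its boundary in the cofibre sequence of $\tau$. Then $\tau z_0=0$.

Use bars for images in $V\otimes\mathbb Q$. Since $\rho_*$ kills decomposable factors,
$$\rho_*y=\sum_T\sigma_T(\omega\otimes2\bar u_1\otimes a^{\otimes3}),\qquad\omega=\bar u_0\wedge\bar u_1\wedge\bar u_2=t_0\wedge t_1\wedge t_2.$$
The class $a$ is spherical. So is $\omega$: up to sign and suspension, it is the image of a stable fundamental class of $Sp(3)$ under the reduced triple diagonal and the retraction to $Q^{\wedge3}$.

The boundary $\delta$ is linear over spherical classes. Moreover $\delta(2\bar u_1)=\eta^3a$, because the second cell of $P$ is attached by a unit multiple of $2\nu$, and $4\nu=\tau\eta^3$. Hence
$$\Theta(z_0)=\sum_T\sigma_T(\omega\otimes t_0^{\otimes4})=\vartheta,$$
again because each pair of points lies on exactly one line. ∎

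### 5.4. The kernel of $\Theta$

Put $M=\Sigma^{-14}M_7$, so that $\Pi=\pi_{15,9}\Gamma M$. The spectrum $M$ has a single bottom cell, in dimension zero.

**Lemma 7.** Every $\partial$-cycle in $H_6(M;\mathbb F_2)$ is a $\partial$-boundary. In degrees 4 and 12, every $\partial$-cycle killed by $\rho_*$ is a $\partial$-boundary.

*Proof.* Let $A=H_*(\Omega;\mathbb F_2)$, with augmentation ideal $\bar A$. Let $T=\bigoplus_{k\ge7}\bar A^{\otimes k}$ be the truncated bar complex, with differential $d_B+\partial$. Give a tensor of length $k$ and homological degree $2j$ the total degree $k+j$. By (1) and exactness of the bar complex in lengths above four, $T$ computes the $\partial$-homology of $M$. Degrees $4,6,12$ of $M$ correspond to total degrees $16,17,20$.

By (6), $H(A,\partial)=\mathbb F_2[u_0,u_2,u_3^2]/(u_0^2)$. In our range we may therefore replace $A$ by its quotient $A'=\mathbb F_2[u_0,u_2]/(u_0^2)$, which has zero differential. Tensors of length seven on $A'$ have total degree $14$, $18$, $19$, or at least $22$, so they do not contribute.

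Let $\xi_i$ be the cobar cocycle dual to $u_i$. In lengths at least eight, the cohomology is given by $\operatorname{Ext}_{A'}(\mathbb F_2,\mathbb F_2)=\mathbb F_2[\xi_0]\otimes\Lambda(\xi_2)$. So the cohomology of $T^*$ in total degrees $16,17,20$ has respective bases
$$\{\xi_0^8\},\qquad\varnothing,\qquad\{\xi_0^{10},\ \xi_0^7\xi_2\}.$$

The cochain dual to $u_0^2$ has total coboundary $\xi_0^2+\xi_1$. Using only cochains of length at least seven, the three classes are thus cohomologous to $\xi_1\xi_0^6$, $\xi_1^3\xi_0^4$ and $\xi_1\xi_0^5\xi_2$. These factor through $\rho_*$. ∎

We use the following 2-primary facts from Toda [To]:

- $\pi_{12}=\pi_{13}=0$, and $2\nu^2=\nu\epsilon=\sigma\epsilon=0$.
- $\pi_{15}=\mathbb Z/32\oplus\mathbb Z/2\{\eta\kappa\}$, where the first summand is the image of $J$.
- $\eta\kappa=\bar\epsilon\in\langle\epsilon,2,\nu^2\rangle$.

**Lemma 8.** The class $\eta\kappa$ on the bottom cell is zero in $\pi_{15}M$.

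*Proof.* The brackets $\langle2\nu,\nu,\epsilon\rangle$, $\langle\nu,\epsilon,2\nu\rangle$ and $\langle\epsilon,2\nu,\nu\rangle$ have zero indeterminacy. The second contains $\langle\nu,\epsilon,2\rangle\nu\subset\pi_{12}\nu=0$. The third contains $\langle\epsilon,2,\nu^2\rangle$. The Jacobi identity therefore gives $\langle2\nu,\nu,\epsilon\rangle=\eta\kappa$.

Let $X=\Sigma^{-2}\Sigma^\infty\Omega$. The composite $\Sigma^\infty\Omega\wedge(S^2)^{\wedge6}\to\Sigma^\infty\Omega^{\wedge7}\to M_7$ gives a map $X\to M$ of degree one on the bottom cell. It suffices to prove the lemma for $X$.

Since $\partial u_2=0$, the attaching map of the 8-cell $u_2$ lifts to $\alpha\in\pi_7X^{(4)}$. The class $\alpha\epsilon$ projects to zero on the 4-cells, because $\nu\epsilon=0$. Since $\pi_{13}=0$, it comes from a class $\gamma\in\pi_{15}$ on the bottom cell. This class dies in $X$, because $\alpha$ does.

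Now apply $r$ to map $X^{(4)}$ to $S^0\cup_{2\nu}e^4$. The class $r\alpha$ projects to an odd multiple of $\nu$ on the top cell, since $Sq^4_*u_2\equiv u_1$. So $r\alpha\epsilon$ is $\langle2\nu,\nu,\epsilon\rangle=\eta\kappa$ on the bottom cell. The map $\pi_{15}\to\pi_{15}(S^0\cup_{2\nu}e^4)$ is injective because $\pi_{12}=0$. Hence $\gamma=\eta\kappa$. ∎

**Lemma 9.** If $z\in\Pi$ and $\Theta(z)=0$, then $\mathrm{Re}(z)=0$.

*Proof.* A lift of $z$ to $\Gamma M^{(2j)}$ has a *leading term* in $\pi_{15-2j,9-j}\mathbb 1\otimes H_{2j}M$. The coefficient group vanishes for $j\ge7$ by (S4). The other groups agree with the $\mathbb C$-motivic stable stems [Ps, GIKR], which are as follows [Is].

| Cell dimension | Coefficient group | Value |
|---|---|---|
| 12 | $\pi_{3,3}$ | $\mathbb F_2\{\eta^3\}$ |
| 10 | $\pi_{5,4}$ | $0$ |
| 8 | $\pi_{7,5}$ | $0$ |
| 6 | $\pi_{9,6}$ | $\mathbb F_2\{\nu^3,\eta\epsilon\}=\eta\,\pi_{8,5}$ |
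| 4 | $\pi_{11,7}$ | $\mathbb F_2\{\eta^2\mu\}$ |
| 2 | $\pi_{13,8}$ | $0$ |

In the bigraded stems, $\eta^4$, $\eta^2\epsilon$ and $\eta^3\mu$ are nonzero, and $\eta\nu=0$.

We use three rules.

1. A leading term is killed by $\eta\otimes\partial$, which is its boundary on the next lower cells.
2. By composing with attaching maps, we can change the lift, without changing $z$, so as to remove a term $\eta\gamma\otimes\partial m$. We can likewise remove $\nu^3\otimes Sq^4_*m$ when $\partial m=0$.
3. If the leading term is $\gamma\otimes m$ with $\Phi(\gamma)=h^3$, then $\rho_*m=0$. Indeed, $\rho_*m$ represents $\Theta(z)=0$ in the corresponding quotient of the skeletal filtration.

On the 12-cells, the leading term is $\eta^3\otimes m$. Rules 1 and 3 give $\partial m=0$ and $\rho_*m=0$. Lemma 7 and rule 2 remove this term. So $z$ lifts to the 6-skeleton.

There the leading term is $\nu^3\otimes m+\eta\epsilon\otimes m'$. Rule 1 gives $\partial m'=0$, so Lemma 7 and rule 2 remove the second summand.

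For the first summand, note that $H_6(M;\mathbb F_2)$ is spanned by two kinds of tensors of monomials. Those of the first kind involve only $u_0$. They are cycles, hence boundaries. Those of the second kind involve $u_1$ once and otherwise only $u_0$. Replacing $u_1$ by $u_2$ in such a tensor gives a $\partial$-cycle, whose $Sq^4_*$ is the original tensor modulo tensors of the first kind. Since $\nu^3$ is divisible by $\eta$, rule 2 removes $\nu^3\otimes m$.

On the 4-cells, the leading term is $\eta^2\mu\otimes m$, and $\Phi(\eta^2\mu)=h^3$. We remove it exactly as on the 12-cells.

So $z$ comes from $\pi_{15,9}\mathbb 1$ on the bottom cell. By (S3), the realization of such a class has Adams–Novikov filtration at least three. Its complex $e$-invariant therefore vanishes. That invariant is injective on the image of $J$ in $\pi_{15}$, so the realization is $0$ or $\eta\kappa$. Lemma 8 finishes the proof. ∎

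*Proof of Theorem A.* By Lemmas 5 and 6, either $e_7$ or $e_7-z_0$ lies in $\ker\Theta$. Since $\tau z_0=0$, we have $\mathrm{Re}(z_0)=0$. Lemma 9 gives $\mathrm{Re}(e_7)=0$, as required. ∎

## 6. Proof of Theorem C

As in [IM], we use cup length in a generalized cohomology theory. Here the theory is symplectic cobordism.

Let $L$ be the tautological quaternionic line bundle over $\mathbb HP^\infty$, with first symplectic Pontryagin class $q=p_1(L)$. Let $\zeta$ be the Möbius bundle over $S^1$, and let $\iota\in\widetilde{MSp}{}^1(S^1)$ be the generator. Ray's classes $\theta_j\in MSp_{4j-3}$ are defined by
$$p_1(\zeta\otimes_{\mathbb R}L)=q+\iota\,\theta(q),\qquad\theta(q)=\sum_{j\ge1}\theta_jq^j.$$
They satisfy $2\theta_j=0$ [Ra]. Vershinin [Ve] proved that some, in fact most, triple products of the classes $\phi_j=\theta_{2j}$ are nonzero; see also [Ba, §1].

Let $x_i\in\widetilde{MSp}{}^{4i-1}(G)$ be the cohomology suspension of the $i$-th symplectic Pontryagin class, with $x_i=0$ for $i>n$. These classes are primitive, and they reduce to exterior generators of $H^*G$. Their squarefree products therefore form a basis of $MSp^*G$. It follows that the primitives are exactly the linear combinations of the $x_i$.

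**Lemma 10.** $x_i^2=\sum_{j\ge1}\theta_j\,x_{2i+j-1}$.

*Proof.* Let $Z=\{(L,g):L\in\mathbb HP^{n-1},\ g\in Sp(L)\}$, an $S^3$-bundle over $\mathbb HP^{n-1}$. Define $\varphi:Z\to G$ by extending $g$ by the identity on $L^\perp$. Put $x=\varphi^*x_1$.

Clutching along $\varphi$ gives a bundle $\ell\oplus L^\perp$ over $S^1\times Z$, where $\ell$ is a line bundle. Its total Pontryagin class is $(1+q+\iota x)/(1+q)$. Hence $\varphi^*x_i=(-q)^{i-1}x$. By the Leray–Hirsch theorem, $\varphi^*$ is injective on primitives.

The class $x$ restricts to $0$ on the section $g=1$, and to $\theta(q)$ on the section $g=-1$. The complement of either section deformation retracts onto the other. So $(x-\theta(q))x=0$, and the asserted identity holds after applying $\varphi^*$. Both sides of the identity are primitive, since the square of an odd-degree primitive is primitive. ∎

Choose a nonzero product $\theta_a\theta_b\theta_c$ of least degree, and let $\mathfrak a$ be the ideal generated by all the $\theta_j$. By minimality, $\mathfrak a^4$ vanishes in that degree. Put
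$$i_1=1,\quad l_1=a+1,$$
$$i_2=\lfloor l_1/2\rfloor+1,\quad l_2=2i_2+b-1,$$
$$i_3=\lfloor l_2/2\rfloor+1,\quad l_3=2i_3+c-1.$$
Then $l_1<2i_2\le l_2<2i_3\le l_3\le a+b+c+3$. For $n\ge l_3$, consider
$$x_{i_1}^2x_{i_2}^2x_{i_3}^2\prod_{\substack{1\le l\le n\\ l\ne l_1,l_2,l_3}}x_l ,$$
a product of $n+3$ reduced classes.

Expand the three squares by Lemma 10. A term with a repeated generator has coefficients in $\mathfrak a^4$, by Lemma 10 again. In a term without repetition, the inequalities above force the three squares to contribute $x_{l_1},x_{l_2},x_{l_3}$, in that order. The coefficient of $x_1\cdots x_n$ is therefore $\theta_a\theta_b\theta_c\ne0$. Hence $\operatorname{cat}Sp(n)\ge n+3$ for all $n\ge a+b+c+3$. ∎

## References

- [Ad] J. F. Adams, *A periodicity theorem in homological algebra*, Proc. Cambridge Philos. Soc. 62 (1966).
- [AM] M. Andrews, H. Miller, *Inverting the Hopf map*, J. Topol. 10 (2017).
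- [Ba] M. Bakuradze, *On vanishing of all fourfold products of the Ray classes in symplectic cobordism*, arXiv:1909.07211.
- [Cl] F. Clarke, *On the K-theory of the loop space of a Lie group*, Proc. Cambridge Philos. Soc. 76 (1974).
- [CLOT] O. Cornea, G. Lupton, J. Oprea, D. Tanré, *Lusternik–Schnirelmann Category*, AMS, 2003.
- [DGI] W. Dwyer, J. Greenlees, S. Iyengar, *Duality in algebra and topology*, Adv. Math. 200 (2006).
- [DHS] E. Devinatz, M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory I*, Ann. of Math. 128 (1988).
- [FGST] L. Fernández-Suárez, A. Gómez-Tato, J. Strom, D. Tanré, *The Lusternik–Schnirelmann category of Sp(3)*, arXiv:math/0111263.
- [GIKR] B. Gheorghe, D. Isaksen, A. Krause, N. Ricka, *ℂ-motivic modular forms*, arXiv:1810.11050.
- [Ha] A. Hattori, *Integral characteristic numbers for weakly almost complex manifolds*, Topology 5 (1966).
- [HPS] M. Hopkins, J. Palmieri, J. Smith, *Vanishing lines in generalized Adams spectral sequences are generic*, Geom. Topol. 3 (1999).
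- [HS] M. Hunziker, M. Sepanski, *Distinguished orbits and the L-S category of simply connected compact Lie groups*, arXiv:0901.2157.
- [IK] N. Iwase, A. Kono, *Lusternik–Schnirelmann category of Spin(9)*, Trans. Amer. Math. Soc. 359 (2007).
- [IM] N. Iwase, M. Mimura, *L-S categories of simply-connected compact simple Lie groups of low rank*, Progr. Math. 215 (2004).
- [Is] D. Isaksen, *Stable stems*, Mem. Amer. Math. Soc. 262 (2019).
- [Ja] I. M. James, *The Topology of Stiefel Manifolds*, Cambridge University Press, 1976.
- [Kl] J. Klein, *The dualizing spectrum of a topological group*, Math. Ann. 319 (2001).
- [KW] J. Klein, E. B. Williams, *Homotopical intersection theory, I*, arXiv:math/0512479.
- [MP] E. Macías-Virgós, M. J. Pereira-Sáez, *An upper bound for the Lusternik–Schnirelmann category of the symplectic group*, arXiv:1202.5570.
- [Ps] P. Pstrągowski, *Synthetic spectra and the cellular motivic category*, arXiv:1803.01804.
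- [Ra] N. Ray, *Indecomposables in Tors MSp*, Topology 10 (1971).
- [Ru] Yu. Rudyak, *On analytical applications of stable homotopy (the Arnold conjecture, critical points)*, Math. Z. 230 (1999).
- [Sch] P. Schweitzer, *Secondary cohomology operations induced by the diagonal mapping*, Topology 3 (1965).
- [To] H. Toda, *Composition Methods in Homotopy Groups of Spheres*, Princeton University Press, 1962.
- [Ve] V. Vershinin, *Computation of the symplectic cobordism ring in dimensions up to 32 and nontriviality of the majority of triple products of Ray elements*, Siberian Math. J. 24 (1983).
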